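\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain} \numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{coro}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\PH}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\id}{\mathrm{id}}
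\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Gauduchon degrees and limits of Moishezon varieties]{Remarks on Gauduchon degrees and limits of Moishezon varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a limit of Moishezon varieties is Moishezon as soon as its singularities are rational in codimension two, which settles a conjecture of Koll\'ar. For arbitrary degenerations, we show that the only obstruction is topological.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible compact complex space of dimension $n.$ If $X$ carries $n$ algebraically independent meromorphic functions, it is called a Moishezon variety. Such spaces are exactly those bimeromorphic to projective varieties, and the smooth ones share many properties of projective manifolds, for instance the $\ddbar$-lemma \cite{dgms}. Projectivity itself behaves badly in families: Hironaka \cite{hironaka} constructed a smooth family of threefolds over the unit disc $\Delta$ in which every fiber except the central one is projective. His central fiber is still Moishezon, and one is led to ask when this weaker property passes to the limit.

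\smallskip

For smooth families the question has a long history. Popovici \cite{po2} answered it affirmatively when $h^{0,1}$ is constant or the central fiber is strongly Gauduchon. Barlet \cite{barlet} and Rao and Tsai \cite{rt} extended these results, and the unconditional statement for smooth families is the subject of \cite{po1,po3}. When the central fiber is singular, the answer can be negative: Looijenga \cite{looijenga} found families of rational surfaces whose limit has one cusp and no non-constant meromorphic function. In \cite[Section 1]{kollar}, Koll\'ar conjectured that mild singularities do not allow such behavior. We take the conjecture in the following form:

\smallskip

{\it If $\pi:X\to\Delta$ is proper and flat, $X_0$ is irreducible with rational singularities, and $X_t$ is Moishezon for $t\neq0,$ then $\pi$ is a Moishezon morphism near $0.$}

\smallskip

Here $\pi$ is called Moishezon if it is bimeromorphic over $\Delta$ to a projective family. Our main result proves the conjecture under a weaker hypothesis.

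\begin{main}
\label{rational}
Let $X$ be a reduced and irreducible complex space, and let $\pi:X\to\Delta$ be a proper surjective holomorphic map whose fibers $X_t,$ $t\ne0,$ are Moishezon varieties. Suppose that the complex space $X_0$ has rational singularities outside an analytic subset of codimension at least three in $X_0.$ Then $\pi$ is Moishezon over a neighborhood of $0.$ In particular, every irreducible component of $X_0$ is Moishezon.
\end{main}

Codimension three is optimal, as recalled in Section \ref{examples}. Nothing is required of the singularities in higher codimension, so that the phenomenon found by Looijenga is special to surfaces:

\begin{coro}
\label{isolated}
In dimension at least three, a flat limit of Moishezon manifolds with only isolated singularities is Moishezon.
\end{coro}

Theorem \ref{rational} is derived in Section \ref{applications} from a criterion which makes no assumption on the central fiber. By a {\it degeneration} we mean a proper surjective holomorphic map $\pi:Y\to\Delta$ from a complex manifold, which has connected fibers and is a submersion over $\Delta^*=\Delta\setminus\{0\}.$ A rational cohomology class is {\it big} if a positive multiple of it is the first Chern class of a big line bundle.

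\begin{main}
\label{criterion}
For a degeneration $\pi:Y\to\Delta,$ the following are equivalent:
\begin{itemize}
\item[1)] $\pi$ is Moishezon.
\item[2)] Some class in $H^2(Y,\QQ)$ is big on uncountably many fibers $Y_t.$
\item[3)] Some holomorphic line bundle on $Y$ is big on $Y_t$ for every $t\neq0.$
\end{itemize}
\end{main}

Thus the only thing that can go wrong is that no polarization extends topologically. In particular, the local invariant cycle theorem has a converse:

\begin{coro}
\label{cycles}
A degeneration which is projective over $\Delta^*$ is Moishezon if and only if every monodromy invariant class in $H^2(Y_t,\QQ)$ comes from $H^2(Y,\QQ).$
\end{coro}

The analytic content of these statements is an extension theorem for real classes, proved in Section \ref{extension}.

\begin{main}
\label{type}
Let $\pi:Y\to\Delta$ be a degeneration and $a\in H^2(Y,\RR).$ Suppose that, for every $t\neq0,$ the manifold $Y_t$ satisfies the $\ddbar$-lemma and the class $a|_{Y_t}$ contains a closed positive $(1,1)$-current. Then the image of $a$ in $H^2(Y,\OO_Y)$ vanishes over a neighborhood of $0.$
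\end{main}

Our proof uses a degree map considered by Chiose and R\u asdeaconu \cite{cr}. They attach to a $\ddbar$-closed $(0,1)$-form $\gamma$ the degree of $\partial\gamma$ with respect to a Gauduchon metric. After normalizing by a scalar elliptic equation, they show that on an astheno-K\"ahler manifold this degree is the only obstruction to finding a closed form in the Aeppli class of $\gamma.$ We have no special metric, so we let the Gauduchon metric vary. In Section \ref{BCcoh} we extend the degree to fibers with normal crossings, and show that a class in $H^1(Y_0,\OO)$ whose degrees all vanish extends to $Y.$ If Theorem \ref{type} failed, the residual class $h$ of a pole in $t$ would not extend. On the other hand, positivity along all the rays in $\Delta^*$ forces every degree of $h$ to vanish.

\smallskip

Some ingredients come from the work on smooth families. Bounding divisors by Gauduchon degrees, and playing the positivity of these degrees against a pole in $t,$ are ideas of Popovici \cite{po1,po2}. The role of the torsion of $R^2\pi_*\OO$ is explicit in \cite{rt,kollar}. The treatment of reducible fibers, and with it Theorems \ref{rational}, \ref{criterion} and \ref{type}, is to our knowledge new.

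\section{Moishezon morphisms and obstructions}
\label{prelim}

\subsection{Moishezon morphisms}

We write $t$ both for the coordinate on $\Delta$ and for its pull-back, and we denote by $n$ the dimension of the fibers. For $n\le1$ the sheaf $R^2\pi_*\OO$ vanishes and Theorem \ref{type} is trivial.

\begin{defn}
A proper holomorphic map $X\to\Delta$ is Moishezon if $X$ is bimeromorphic over $\Delta$ to a closed analytic subspace of $\PP^N\times\Delta,$ for some $N.$
\end{defn}

By Hironaka's Chow lemma \cite{flattening}, after shrinking $\Delta$ such an $X$ admits a modification which is smooth and projective over $\Delta.$ Hence every irreducible component of $X_0$ is the image of a projective variety, and so is Moishezon.

\smallskip

We will use three standard facts on compact complex manifolds. A line bundle whose first Chern class is big is itself big. The sum of a big class and a big or effective class is big. The push-forward of a big class by a modification is big. Each of them reduces to the projective case by passing to a projective modification.

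\smallskip

For a degeneration $\pi:Y\to\Delta,$ the inclusion $Y_0\subset Y$ induces an isomorphism in singular cohomology. The degeneration is {\it semistable} if $Y_0$ is a reduced divisor with simple normal crossings. By \cite{kkms}, any degeneration becomes semistable after shrinking $\Delta,$ a base change $t=s^e,$ and a modification supported over the origin.

\subsection{The obstruction to extending a line bundle}

For $a\in H^2(Y,\RR),$ let $a^{0,2}$ be its image in
$$
H^2(Y,\OO_Y)=H^0(\Delta,R^2\pi_*\OO_Y).
$$
The equality holds because $\Delta$ is Stein and the direct images are coherent. By the exponential sequence, an integral class $a$ is the first Chern class of a holomorphic line bundle if and only if $a^{0,2}=0.$ The next observation is well-known, see \cite{rt,kollar}.

\begin{lemma}
\label{torsion}
If $a|_{Y_t}$ contains a closed $(1,1)$-current for uncountably many $t,$ then the section $a^{0,2}$ has discrete support. In particular, after shrinking $\Delta,$ we have $t^ka^{0,2}=0$ for some $k\geq0.$
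\end{lemma}

\begin{proof}
By Grauert's theorems, outside a discrete set $R^2\pi_*\OO_Y$ is a vector bundle with fibers $H^2(Y_t,\OO).$ There, $a^{0,2}$ is a holomorphic section with uncountably many zeros, and so it vanishes.
\end{proof}

\section{Bott-Chern and Aeppli cohomologies of the central fiber}
\label{BCcoh}

Let $V$ be a compact connected complex manifold of dimension $n\geq2.$ A {\it Gauduchon form} on $V$ is a positive definite $\ddbar$-closed $(n-1,n-1)$-form $\Omega.$ Such forms always exist \cite{gauduchon}. The operator $u\mapsto i\ddbar u\wedge\Omega$ on real functions is elliptic of index zero, and its kernel consists of the constants. Therefore:
\begin{equation}
\label{range}
\text{its image consists of the real $(n,n)$-forms of integral zero.}
\end{equation}
We also recall that integration gives a perfect pairing between the Bott-Chern group $H^{1,1}_{BC}(V,\CC)$ and the Aeppli group $H_A^{n-1,n-1}(V,\CC)$ \cite{sch}.

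\smallskip

Throughout this section $\pi:Y\to\Delta$ is semistable, $n\ge 2,$ and $V_1,\dots,V_r$ are the components of $Y_0.$ Let $s_j$ be the canonical section of $\OO_Y(V_j).$ Choose Hermitian metrics on these line bundles such that
$$
|s_1|\cdots|s_r|=|t|.
$$
Let $\rho_j$ be the smooth closed real $(1,1)$-form on $Y$ which equals $-i\ddbar\log|s_j|^2$ outside $V_j.$ Notice that $\rho_1+\dots+\rho_r=0.$

\subsection{Gauduchon systems}

Given forms $\Omega_i$ of type $(n-1,n-1)$ on the $V_i$ and a $(1,1)$-form $\theta$ on $Y,$ we set
$$
\deg_\Omega\theta=\sum_{i=1}^r\int_{V_i}\theta\wedge\Omega_i.
$$

\begin{defn}
A Gauduchon system is a collection $\Omega=(\Omega_1,\dots,\Omega_r)$ of Gauduchon forms on $V_1,\dots,V_r$ such that $\deg_\Omega\rho_j=0$ for every $j.$
\end{defn}

No compatibility is imposed along the intersections $V_i\cap V_j.$ The following lemma is a version of Zariski's lemma, followed by the normalization used in \cite{cr}.

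\begin{lemma}
\label{normalize}
Gauduchon systems exist. If $\Omega$ is one, and $\theta$ is a smooth real $(1,1)$-form on $Y$ with $\deg_\Omega\theta<0,$ then there exist $d_j\in\RR$ and smooth real functions $u_i$ on $V_i$ such that
$$
\Big(\theta+\sum_jd_j\rho_j+i\ddbar u_i\Big)\wedge\Omega_i<0
$$
at every point of $V_i,$ for every $i.$
\end{lemma}

\begin{proof}
Take arbitrary Gauduchon forms $\Omega_i,$ and let $M$ be the matrix with entries $m_{ij}=\int_{V_i}\rho_j\wedge\Omega_i.$ Its rows sum to zero. For $i\neq j,$ the Poincar\'e-Lelong formula and $\ddbar\Omega_i=0$ give
$$
m_{ij}=2\pi\int_{V_i\cap V_j}\Omega_i,
$$
which is positive if $V_i$ meets $V_j$ and zero otherwise. Since $Y_0$ is connected, the Perron-Frobenius theorem applies to $M+cI$ for large $c.$ It shows that $M$ has rank $r-1,$ and that there are $c_i>0$ with $\sum_ic_im_{ij}=0$ for all $j.$ Then $(c_i\Omega_i)$ is a Gauduchon system.

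If $\Omega$ is already a Gauduchon system, the columns of $M$ also sum to zero. The image of $M$ is then the hyperplane $\sum x_i=0.$ Hence we can choose the $d_j$ so that
$$
\int_{V_i}\Big(\theta+\sum_jd_j\rho_j\Big)\wedge\Omega_i=\frac1r\deg_\Omega\theta<0
$$
for every $i.$ The functions $u_i$ are provided by (\ref{range}).
\end{proof}

\subsection{Degrees of limits of positive classes}

\begin{prop}
\label{positive}
Let $t_\nu\to0$ in $\Delta^*,$ and let $\theta_\nu$ be smooth real $(1,1)$-forms on $Y$ converging locally uniformly to a smooth form $\theta.$ Suppose that $\theta_\nu$ is closed on $Y_{t_\nu},$ and that
$$
\theta_\nu|_{Y_{t_\nu}}+i\ddbar\varphi_\nu\geq0
$$
for a quasi-plurisubharmonic function $\varphi_\nu$ on $Y_{t_\nu}.$ Then $\deg_\Omega\theta\geq0$ for every Gauduchon system $\Omega.$
\end{prop}

\begin{proof}
Suppose that $\deg_\Omega\theta<0.$ Take $d_j$ and $u_i$ as in Lemma \ref{normalize}, and extend each $u_i$ smoothly to $Y.$ For a constant $K>0,$ put
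$$
\eta=\theta+\sum_jd_j\rho_j+\frac1K\sum_ji\partial u_j\wedge\bar\partial u_j.
$$
We fix $K$ so large that
\begin{equation}
\label{negative}
(\eta+i\ddbar u_i)\wedge\Omega_i<0\quad\text{on }V_i,\quad i=1,\dots,r.
\end{equation}
We also fix a Hermitian metric $\omega$ on $Y.$ Below, $C$ denotes constants independent of $\nu.$

\smallskip

The functions $u_i$ need not agree on the intersections, and we interpolate between them using the logarithmic coordinates familiar from \cite{bj}. On $Y_{t_\nu},$ let
$$
\lambda_j=\frac{\log|s_j|^2}{\log|t_\nu|^2},\qquad
w_\nu=-\sum_jd_j\log|s_j|^2+\sum_j\lambda_ju_j-K\sum_j\lambda_j^2.
$$
We have $\sum\lambda_j=1$ and $\lambda_j\geq-C/|\log|t_\nu||,$ so the $\lambda_j$ are uniformly bounded. Moreover, $i\ddbar\lambda_j=-\rho_j/\log|t_\nu|^2$ tends uniformly to zero. Since
$$
i\partial\lambda_j\wedge\bar\partial u_j+i\partial u_j\wedge\bar\partial\lambda_j
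\leq K\,i\partial\lambda_j\wedge\bar\partial\lambda_j+\frac1K\,i\partial u_j\wedge\bar\partial u_j,
$$
we obtain on $Y_{t_\nu},$ for some $\varepsilon_\nu\to0,$
$$
\theta_\nu+i\ddbar w_\nu\leq\eta+\sum_j\lambda_j\,i\ddbar u_j
-K\sum_ji\partial\lambda_j\wedge\bar\partial\lambda_j+\varepsilon_\nu\omega.
$$

Let $p_\nu$ be a point where the upper semicontinuous function $\varphi_\nu-w_\nu$ attains its maximum on $Y_{t_\nu}.$ The form $\theta_\nu+i\ddbar w_\nu$ is semipositive on $T_{p_\nu}Y_{t_\nu}.$ Otherwise, $\varphi_\nu-w_\nu$ would be strictly subharmonic on a small disc centered at $p_\nu.$ Therefore
\begin{equation}
\label{atmax}
0\leq K\sum_ji\partial\lambda_j\wedge\bar\partial\lambda_j
\leq\eta+\sum_j\lambda_j\,i\ddbar u_j+\varepsilon_\nu\omega\leq C\omega
\quad\text{on }T_{p_\nu}Y_{t_\nu}.
\end{equation}

Passing to a subsequence, we may assume that $p_\nu\to p\in Y_0.$ Renumber the components so that those through $p$ are $V_1,\dots,V_q.$ Choose coordinates $z_1,\dots,z_{n+1}$ centered at $p$ with $t=z_1\cdots z_q$ and $V_j=\{z_j=0\}$ for $j\le q.$ After a further subsequence and renumbering, $|z_1|\leq|z_j|$ at $p_\nu$ for all $j\le q.$ The vectors
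$$
v_j=\frac{\partial}{\partial z_j}-\frac{z_1}{z_j}\frac{\partial}{\partial z_1}\quad(2\leq j\leq q),
\qquad v_j=\frac{\partial}{\partial z_j}\quad(j>q)
$$
form a bounded basis of $T_{p_\nu}Y_{t_\nu}.$ For $2\le j\le q$ we have
$$
\partial\lambda_j(v_j)=\frac{z_j^{-1}+O(1)}{\log|t_\nu|^2},
$$
and (\ref{atmax}) implies
$$
|z_j(p_\nu)|^{-1}\leq C\,|\log|t_\nu||.
$$
This estimate has two consequences. First, $\lambda_j(p_\nu)\to0$ for $2\leq j\leq q.$ The same is clear for $j>q,$ and so $\lambda_1(p_\nu)\to1.$ Second, at $p_\nu$ and for $2\le j\le q,$
$$
\Big|\frac{z_1}{z_j}\Big|=\frac{|t_\nu|}{|z_j|\,|z_2\cdots z_q|}
\leq|t_\nu|\,\big(C\,|\log|t_\nu||\big)^q\to0.
$$
Thus $v_2,\dots,v_{n+1}$ converge to a basis of $T_pV_1.$ Passing to the limit in (\ref{atmax}), we find that $\eta+i\ddbar u_1$ is semipositive on $T_pV_1.$ This contradicts (\ref{negative}).
\end{proof}

\subsection{The kernel of the degree maps}

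For $h\in H^1(Y_0,\OO_{Y_0}),$ let $\gamma_i$ be a Dolbeault representative of $h|_{V_i}.$ Given a Gauduchon system $\Omega,$ we define
$$
L_\Omega(h)=\sum_i\int_{V_i}\partial\gamma_i\wedge\Omega_i.
$$
This is independent of the representatives because $\ddbar\Omega_i=0.$ For $r=1$ it is the map $L$ of \cite{cr}, restricted to Dolbeault classes.

\begin{prop}
\label{kernel}
If $L_\Omega(h)=0$ for every Gauduchon system $\Omega,$ then $h$ is the restriction of a class in $H^1(Y,\OO_Y).$
\end{prop}

\begin{proof}
On a complex manifold, let $\PH$ be the sheaf of complex valued pluriharmonic functions. On $Y_0,$ let $\PH$ be the sheaf of continuous functions which are pluriharmonic on each component. In both cases there is an exact sequence
\begin{equation}
\label{PH}
0\to\CC\to\OO\oplus\overline\OO\to\PH\to0,
\end{equation}
with maps $c\mapsto(c,-c)$ and $(f,\bar g)\mapsto f+\bar g.$ To check surjectivity at $x\in Y_0,$ write a germ $u$ on each branch as $u(x)+f_i+\bar g_i$ with $f_i(x)=g_i(x)=0.$ This decomposition is unique, so the $f_i$ agree on the intersections of the branches, as do the $g_i.$ Hence they define holomorphic germs on $Y_0.$

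We denote by $\iota:H^1(\OO)\to H^1(\PH)$ the map induced by inclusion. On a manifold, the operator $\ddbar$ identifies $H^1(\PH)$ with $H^{1,1}_{BC},$ and $\iota$ takes the Dolbeault class of $\gamma$ to the Bott-Chern class of $\partial\gamma.$

\smallskip

{\it Step 1.} Fix a Gauduchon system $\Omega.$ Let $\Psi=(\Psi_i)$ be a collection of real $\ddbar$-closed $(n-1,n-1)$-forms with $\deg_\Psi\rho_j=0$ for all $j.$ For small $\varepsilon,$ the collection $\Omega+\varepsilon\Psi$ is again a Gauduchon system, and therefore
$$
\sum_i\int_{V_i}\partial\gamma_i\wedge\Psi_i=0.
$$
Since the $\rho_j$ are real, the same holds for complex $\Psi.$ By the duality between Bott-Chern and Aeppli cohomologies, the element $([\partial\gamma_i])_i$ of $\bigoplus_iH^{1,1}_{BC}(V_i,\CC)$ lies in the span of the elements $([\rho_j|_{V_i}])_i.$ In other words, there is a class
$$
\rho=\sum_j\delta_j[\rho_j]\in H^1(Y,\PH),\qquad\delta_j\in\CC,
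$$
such that $\xi=\iota(h)-\rho|_{Y_0}$ restricts to zero on every $V_i.$

\smallskip

{\it Step 2.} We claim that $\xi$ comes from $H^1(Y_0,\CC).$ Represent $\xi$ by a cocycle $\xi_{\alpha\beta}$ on a cover by coordinate polydiscs $U_\alpha,$ centered at points $x_\alpha\in Y_0,$ in which $Y_0$ is a union of coordinate hyperplanes. On $V_i$ we can write
$$
\xi_{\alpha\beta}=u_{i,\beta}-u_{i,\alpha},
$$
with $u_{i,\alpha}$ pluriharmonic on $V_i\cap U_\alpha.$ The differences $u_{i,\alpha}-u_{j,\alpha}$ patch to a pluriharmonic function on the compact manifold $V_i\cap V_j,$ which must be locally constant. Hence the functions $u_{i,\alpha}-u_{i,\alpha}(x_\alpha)$ agree on the intersections, and define a section $u_\alpha$ of $\PH$ over $Y_0\cap U_\alpha.$ The cocycle $\xi_{\alpha\beta}-u_\beta+u_\alpha$ is locally constant, which proves the claim.

\smallskip

{\it Step 3.} We now have $\iota(h-c)=\rho|_{Y_0}$ for some $c\in H^1(Y_0,\CC).$ By (\ref{PH}), the image of $\rho$ in $H^2(Y,\CC)=H^2(Y_0,\CC)$ vanishes. Thus $\rho$ is the image of a class $(\kappa,\kappa')\in H^1(Y,\OO)\oplus H^1(Y,\overline\OO).$ It follows that
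$$
(h-c-\kappa|_{Y_0},\,-\kappa'|_{Y_0})
$$
maps to zero in $H^1(Y_0,\PH),$ and so comes from some $c'\in H^1(Y_0,\CC).$ We conclude that $h=\kappa|_{Y_0}+c+c'$ in $H^1(Y_0,\OO).$ Both $c$ and $c'$ extend to $H^1(Y,\CC),$ and therefore $h$ extends to $H^1(Y,\OO_Y).$
\end{proof}

\section{A new extension theorem}
\label{extension}

\begin{proof}[Proof of Theorem \ref{type}]
Let $A$ be a closed real $2$-form on $Y$ representing $a,$ so that $A^{0,2}$ represents $a^{0,2}.$ We may assume that $\pi$ is semistable. Indeed, let $g:Y'\to Y$ be a semistable reduction of degree $e.$ The class $g^*a$ satisfies the hypotheses. If $g^*A^{0,2}=\bar\partial\beta,$ then $eA^{0,2}=\bar\partial g_*\beta$ as currents, and so $a^{0,2}=0.$

By Lemma \ref{torsion}, after shrinking $\Delta$ there is a smallest $k\geq0$ with $t^ka^{0,2}=0.$ Suppose that $k\geq1,$ and choose a smooth $(0,1)$-form $\gamma$ on $Y$ with
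$$
\bar\partial\gamma=t^kA^{0,2}.
$$

We first attach to $\gamma$ a class on the central fiber. On a Stein cover $(U_\alpha)$ of $Y$ we solve, in turn,
$$
A^{0,2}=\bar\partial b_\alpha,\qquad b_\beta-b_\alpha=\bar\partial b_{\alpha\beta},\qquad
\gamma-t^kb_\alpha=\bar\partial g_\alpha.
$$
Up to sign, the \v Cech coboundary $\delta(b_{\alpha\beta})$ is a holomorphic cocycle representing $a^{0,2}.$ The functions
$$
h_{\alpha\beta}=g_\beta-g_\alpha+t^kb_{\alpha\beta}
$$
are holomorphic, and $\delta(h_{\alpha\beta})=t^k\delta(b_{\alpha\beta}).$ Their restrictions to $Y_0$ therefore define a class $h\in H^1(Y_0,\OO).$ The form $\gamma|_{V_i}$ represents $h|_{V_i}.$ Moreover, the connecting homomorphism of
\begin{equation}
\label{restriction}
0\to\OO_Y\xrightarrow{\ t\ }\OO_Y\to\OO_{Y_0}\to0
\end{equation}
takes $h$ to $\pm t^{k-1}a^{0,2},$ which is non-zero by the choice of $k.$

\smallskip

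Next we compute the degrees of $h.$ For $t\neq0,$ the form
$$
\Theta_t=\big(A-2\Re\,d(t^{-k}\gamma)\big)\big|_{Y_t}
=\big(A^{1,1}-2\Re(t^{-k}\partial\gamma)\big)\big|_{Y_t}
$$
is closed, real and of type $(1,1),$ and it represents $a|_{Y_t}.$ This class contains a closed positive current. By the $\ddbar$-lemma on $Y_t,$ we have $\Theta_t+i\ddbar\varphi_t\geq0$ for some quasi-plurisubharmonic function $\varphi_t.$

Let $\zeta$ be any complex number of modulus one. As $k\geq1,$ there is a sequence $t_\nu\to0$ with $|t_\nu|^k/t_\nu^k=-\zeta.$ The forms
$$
\theta_\nu=|t_\nu|^kA^{1,1}+2\Re(\zeta\,\partial\gamma)
$$
converge to $2\Re(\zeta\,\partial\gamma)$ on $Y,$ and restrict to $|t_\nu|^k\Theta_{t_\nu}$ on $Y_{t_\nu}.$ Proposition \ref{positive} gives
$$
\Re\big(\zeta L_\Omega(h)\big)\geq0
$$
for every Gauduchon system $\Omega.$ Since $\zeta$ is arbitrary, $L_\Omega(h)=0.$

By Proposition \ref{kernel}, the class $h$ extends to $Y.$ It is then killed by the connecting homomorphism of (\ref{restriction}), a contradiction. Hence $k=0.$
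\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume 1), and let $Y\dashrightarrow\PP^N\times\Delta$ be bimeromorphic onto its image. As $Y$ is smooth, this map is defined by sections of a line bundle on $Y.$ That line bundle is big on all but countably many fibers, which gives 2).

\smallskip

Assume 2). Replacing the class by a multiple, we may take it to be an integral class $a.$ By Lemma \ref{torsion}, $a^{0,2}$ is supported on a discrete set $B,$ which we may take to contain $0.$ Since $\Delta\setminus B$ is Stein, over it we have $a=c_1(\LL^\circ)$ for a line bundle $\LL^\circ.$ Outside a countable set of values of $t,$ all the functions
$$
t\mapsto h^0\big(Y_t,(\LL^\circ)^{m}\big),\qquad m\geq1,
$$
take their minimal values. At least one fiber on which $a$ is big lies outside that set. Therefore $\LL^\circ$ is big on $Y_t$ for every $t\notin B.$

These fibers are Moishezon manifolds. They satisfy the $\ddbar$-lemma \cite{dgms}, and $a|_{Y_t}$ contains a positive current. Theorem \ref{type}, applied to a small disc around each point of $B,$ shows that $a^{0,2}=0.$ Thus $a=c_1(\LL)$ for a line bundle $\LL$ on $Y.$ It is big on $Y_t$ for $t\notin B,$ and then for all $t\neq0$ by semicontinuity. This proves 3).

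\smallskip

Assume 3). The sheaves $\pi_*\LL^m$ are torsion free, hence free on $\Delta.$ Outside a countable set, their fibers are the spaces $H^0(Y_t,\LL^m)$ for all $m.$ For some $m,$ the linear system $|\LL^m|_{Y_t}|$ defines a map which is bimeromorphic onto its image for uncountably many such $t.$ A basis of $\pi_*\LL^m$ then defines a meromorphic map $Y\dashrightarrow\PP^N\times\Delta$ which is generically finite of degree one onto its image. This proves 1).
\end{proof}

\section{Applications}
\label{applications}

\subsection{Smooth families and invariant cycles}

We first recover the statement for smooth families \cite{po1,po3}, in the form with uncountably many fibers considered in \cite{rt}.

\begin{cor}
Let $\pi:Y\to\Delta$ be a proper holomorphic submersion with connected fibers. If uncountably many fibers are Moishezon, then $\pi$ is Moishezon, and so are all its fibers.
\end{cor}

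\begin{proof}
The group $H^2(Y,\QQ)$ is countable and restricts isomorphically to each fiber. Hence a single class is big on uncountably many fibers, and Theorem \ref{criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cycles}]
The class of a relatively ample line bundle over $\Delta^*$ is monodromy invariant. If it comes from $H^2(Y,\QQ),$ then $\pi$ is Moishezon by Theorem \ref{criterion}.

Conversely, suppose that $\pi$ is Moishezon. Over a smaller disc there is a modification $g:Y'\to Y$ with $Y'$ smooth and projective over $\Delta.$ The pull-back to $Y'_t$ of an invariant class extends to $Y',$ by the local invariant cycle theorem \cite{clemens,saito}. Pushing this extension forward by $g$ gives an extension to $Y.$
\end{proof}

\subsection{Rational singularities}

To deduce Theorem \ref{rational}, it remains to extend a polarization topologically. For projective families, the effect of rational singularities on the monodromy was studied by Kerr, Laza and Saito \cite{kls}. Our total space is not known to be K\"ahler, so the argument has to be local. It relies on the following result.

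\begin{thm}[N\'emethi \cite{nemethi}, Ozsv\'ath and Szab\'o {\cite[Theorem 1.4]{os}}]
\label{filling}
The link of a rational surface singularity is a rational homology sphere, and every symplectic filling of it has negative definite intersection form.
\end{thm}

For the Milnor fiber of a smoothing, this goes back to Steenbrink \cite{steenbrink}.

\smallskip

Let $\pi:X\to\Delta$ be as in Theorem \ref{rational}. Let $\mu:Y\to X$ be a projective resolution which is an isomorphism over the regular locus, and for which $E=\mu^{-1}(\operatorname{Sing}X)$ is a divisor. After shrinking $\Delta,$ the map $Y\to\Delta$ is a degeneration and $Y_t\to X_t$ is a resolution for $t\neq0.$

Let $\IC_X$ be the intersection complex of $X,$ normalized to be $\QQ$ in degree $0$ on the regular locus. We denote by $\psi$ and $\phi$ its complexes of nearby and vanishing cycles, and by $T$ the monodromy of $\psi.$ There is a distinguished triangle
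\begin{equation}
\label{triangle}
\IC_X|_{X_0}\to\psi\to\phi\xrightarrow{+1}.
\end{equation}
We recall four standard facts, for which we refer to \cite{bbd,dimca,saito}.
\begin{itemize}
\item[a)] $\IC_X$ is a direct summand of $R\mu_*\QQ_Y.$ The inclusion and the projection can be taken to be the identity over the regular locus.
\item[b)] $\psi[n]$ and $\phi[n]$ are perverse sheaves on $X_0.$ As $\IC_X[n+1]$ has no subobject or quotient supported on $X_0,$ the perverse sheaf $\phi[n]$ is isomorphic to the image of $T-\id$ on $\psi[n].$
\item[c)] Suppose that $P[n]$ is perverse on $X_0,$ and let $j$ be the inclusion of a stratum of codimension $c.$ Then $\HH^q(j^*P)=0$ for $q>c,$ and $\HH^q(j^!P)=0$ for $q<c.$ If the support of $P$ has codimension at least $c,$ then $\HH^q(P)=0$ for $q<c.$
\item[d)] For $\Delta$ small and $t\neq0,$ the first arrow of (\ref{triangle}) induces on hypercohomology the restriction map $H^q(X,\IC_X)\to H^q(X_t,\IC_X).$
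\end{itemize}

Choose a Whitney stratification of $X$ adapted to $X_0,$ to its singular locus, and to $R\mu_*\QQ_Y.$ By hypothesis, there is an analytic subset $Z\subset X_0$ of codimension at least three such that $W=X_0\setminus Z$ has rational singularities. In particular $W$ is normal. Enlarging $Z,$ we may assume that $S=\operatorname{Sing}W$ is empty or a manifold of dimension $n-2,$ whose finitely many components are open subsets of strata. Along $W\setminus S$ the space $X$ is smooth and $\pi$ is a submersion. There we have $\psi=\QQ$ and $T=\id.$

\begin{lemma}
\label{finite}
There is an integer $e\geq1$ such that $T^e=\id$ on $\psi|_W.$
\end{lemma}

\begin{proof}
Let $z$ be a general point of a component of $S.$ Let $\Sigma\subset X$ be a normal slice to $S$ at $z,$ obtained as a general fiber of a local map $X\to\CC^{n-2}$ which is \'etale on $S.$ By Bertini's theorem, $\mu^{-1}(\Sigma)$ is smooth, and $(\Sigma\cap X_0,z)$ is a rational surface singularity. Its link $\Lambda$ is a rational homology sphere. Writing $j:S\to W$ for the inclusion, we deduce that $j^!\QQ_W$ is concentrated in degree $4.$

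By c), the natural map $\HH^q(\psi)_z\to H^q(\Lambda,\QQ)$ is bijective for $q=0$ and injective for $q=1,$ while $\HH^q(\psi)_z=0$ for $q>2.$ Truncation therefore gives a triangle
\begin{equation}
\label{truncation}
\QQ_W\to\psi|_W\to j_*\mathcal V[-2]\xrightarrow{+1},
\end{equation}
where $\mathcal V$ is a local system on $S.$ The monodromy acts on this triangle, and is the identity on $\QQ_W.$

\smallskip

We claim that $T$ has finite order on $\mathcal V.$ Let $F$ be the Milnor fiber of $\pi|_\Sigma$ at $z,$ and put $\widetilde F=\mu^{-1}(F).$ Nearby cycles commute with proper direct images and with restriction to a normal slice \cite{schurmann}. Hence, by a), $\mathcal V_z$ is a $T$-equivariant direct summand of $H^2(\widetilde F,\QQ).$

The smooth surface $\widetilde F$ is projective over the Stein space $F,$ and is isomorphic to it near the boundary. Thus it is K\"ahler, with strictly pseudoconvex boundary diffeomorphic to $\Lambda.$ It is a symplectic filling of $\Lambda,$ and by Theorem \ref{filling} its intersection form is negative definite. The monodromy is induced by an orientation preserving diffeomorphism of $\widetilde F.$ It acts on $H_2(\widetilde F,\ZZ)/\text{torsion}$ as an isometry of a definite lattice, and so has finite order. This proves the claim.

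\smallskip

Choose $e$ with $T^e=\id$ on $\mathcal V.$ The endomorphism $T^e-\id$ of $\psi|_W$ vanishes on $\QQ_W,$ so it factors through a morphism $j_*\mathcal V[-2]\to\psi|_W.$ The composite of this morphism with the second arrow of (\ref{truncation}) is the endomorphism $T^e-\id=0$ of $j_*\mathcal V[-2].$ Hence it lifts to an element of
$$
\operatorname{Hom}(j_*\mathcal V[-2],\QQ_W)=\operatorname{Hom}(\mathcal V[-2],j^!\QQ_W).
$$
This group is zero, since $\mathcal V[-2]$ sits in degree $2$ and $j^!\QQ_W$ in degree $4.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
Assume first that $e=1$ in Lemma \ref{finite}. By b), the complex $\phi$ is supported on $Z.$ By c), $\HH^q(\phi)=0$ for $q<3,$ and so $H^2(X_0,\phi)=0.$ From (\ref{triangle}) and d), we see that
\begin{equation}
\label{onto}
H^2(X,\IC_X)\to H^2(X_t,\IC_X)
\end{equation}
is surjective for every $t\neq0$ in a small disc, which we call $\Delta$ again.

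Fix such a $t.$ The manifold $Y_t$ is Moishezon, so it has a big class $\ell\in H^2(Y_t,\QQ).$ Using a), we project $\ell$ to $H^2(X_t,\IC_X),$ lift it by (\ref{onto}), and include the lift in $H^2(Y,\QQ).$ The resulting class $a$ agrees with $\ell$ on $Y_t\setminus E.$ Hence $a|_{Y_t}-\ell$ is a rational combination of the components of $E\cap Y_t.$ For a large integer $N,$ the restriction of $a+N[E]$ to $Y_t$ is the sum of $\ell$ and an effective class, and so it is big.

As $H^2(Y,\QQ)$ is countable, one class is big on uncountably many fibers. By Theorem \ref{criterion}, the map $Y\to\Delta$ is Moishezon, and so is $\pi.$

\smallskip

In general, let $X'$ be obtained from $X$ by the base change $t=s^e.$ It is reduced and irreducible, with the same fibers as $X.$ Its complex of nearby cycles is $\psi,$ with monodromy $T^e.$ By the first case, $X'$ is Moishezon over a small disc.

Choose a resolution $Y'$ of $X'$ which admits a holomorphic map $g:Y'\to Y,$ and shrink the disc so that $Y'$ is a degeneration. By Theorem \ref{criterion}, there is a line bundle $\LL$ on $Y'$ which is big on $Y'_s$ for $s\neq0.$ For small $t\neq0,$ the preimage $g^{-1}(Y_t)$ is the disjoint union of the $e$ fibers $Y'_s$ with $s^e=t,$ and each of them is a modification of $Y_t.$ Thus $g_*c_1(\LL)\in H^2(Y,\QQ)$ restricts on $Y_t$ to a sum of big classes. A last application of Theorem \ref{criterion} shows that $\pi$ is Moishezon near $0.$ The assertion about $X_0$ follows from Section \ref{prelim}.
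\end{proof}

\begin{proof}[Proof of Corollary \ref{isolated}]
Flatness over $\Delta$ and the smoothness and connectedness of the fibers $X_t,$ $t\neq0,$ make the total space reduced and irreducible. The singular locus of $X_0$ has codimension $n\geq3,$ and Theorem \ref{rational} applies.
\end{proof}

\begin{rmk}
In the conjecture stated in the Introduction, $X_0$ is normal and connected. By flatness, after shrinking $\Delta$ the same is true of $X$ and of all the fibers. The conjecture is therefore a special case of Theorem \ref{rational}.
\end{rmk}

\section{Sharpness of the hypotheses}
\label{examples}

\subsection{Cusp singularities}

An Inoue-Hirzebruch surface with two cycles of rational curves has no non-constant meromorphic function. Contracting one of the cycles gives a normal surface $X_0$ with one cusp. When the cusp is smoothable, for example when it is a hypersurface singularity, Looijenga \cite{looijenga} showed that $X_0$ deforms to smooth rational surfaces.

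Multiplying such a family by $\PP^{n-2},$ we obtain for every $n\geq2$ a family of projective $n$-folds with a normal limit which is not Moishezon. The non-rational locus of this limit has codimension two. Hence the codimension in Theorem \ref{rational}, and the dimension in Corollary \ref{isolated}, cannot be lowered. By Theorem \ref{criterion}, the failure in these examples is topological: no class on a resolution of the total space is big on the general fiber.

\subsection{Smooth families}

Hironaka's example \cite{hironaka} shows that the conclusion of Theorem \ref{rational} cannot be strengthened to projectivity. Nor does the theorem extend to smaller algebraic dimensions. Fujiki and Pontecorvo \cite{fp} found smooth families of surfaces in which the algebraic dimension drops from one to zero in the limit.

\begin{rmk}
Theorem \ref{type} applies to transcendental classes, but the passage to Theorem \ref{criterion} uses sections of line bundles. We do not prove the K\"ahler analogue of Theorem \ref{rational}, namely that a limit of compact K\"ahler manifolds belongs to Fujiki's class $\mathcal C,$ even for smooth families.
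\end{rmk}

\end{document}
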